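\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[capitalise]{cleveref}

\newcommand{\E}{{\mathbb{E}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\intr}{{\rm int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Refined bounds for Hadwiger's covering problem in $\mathbb{E}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Illumination number, covering by smaller homothetic copies, centrally symmetric convex body, shadow boundary, mean width}
\subjclass[2020]{Primary 52A15; Secondary 52A40, 52C17}

\begin{document}

\begin{abstract}
We prove that a centrally symmetric convex body in $\E^3$ which is not a parallelepiped can be covered by $6$ smaller homothetic copies. This is best possible; the previous bound was $8$, due to Lassak (1984). We also prove that an arbitrary convex body in $\E^3$ can be covered by $7$ smaller homothetic copies together with one copy of ratio $2/3$. This strengthens the recent theorem of Aiger, Har-Peled and \v{Z}u\v{z}i\'c that $8$ smaller copies suffice. The proofs do not use a computer.
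\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a convex body in $\E^n$, i.e., a compact convex set whose interior $\intr(K)$ is not empty. A smaller homothetic copy of $K$ is a translate of $\lambda K$ with $0<\lambda<1$, and $\lambda$ is its ratio. We write $C(A,B)$ for the least number of translates of $B$ that cover $A$. Then $C(K,\intr(K))$ is the least number of smaller homothetic copies covering $K$, and by a theorem of Boltyanski~\cite{Bo} it is also the least number of directions illuminating the boundary of $K$. Let $H_n$ be the maximum of this quantity over all convex bodies in $\E^n$. Hadwiger's conjecture~\cite{Ha} has two parts: $H_n=2^n$, and the maximum is attained only by parallelotopes. For $n=2$ both parts were proved by Levi~\cite{Le}. The history of the problem is surveyed in~\cite{BK}.

In high dimensions the best estimate is Gorodzha's~\cite{Go} recent bound
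\[
H_n\le 2^n(n\ln n+n\ln\ln n+O(n)).
\]
For $n=3$, Lassak obtained $H_3\le34$ in~\cite{La88} and $H_3\le20$ in~\cite{La98}, Papadoperakis~\cite{Pa} proved $H_3\le16$, and Prymak~\cite{Pr} reached $H_3\le14$ with computer assistance. In November 2026, Aiger, Har-Peled and \v{Z}u\v{z}i\'c~\cite{AHZ} proved that $H_3=8$.

What remains in $\E^3$ is the second part of the conjecture, which says that the eighth copy is needed only for parallelepipeds. It was confirmed for bodies close to the cube by Livshyts and Tikhomirov~\cite{LT}, and for bodies with five pairwise antipodal points by Wu~\cite{Wu}. For centrally symmetric bodies the bound $8$ was proved by Lassak~\cite{La84} in 1984, and to our knowledge it has not been lowered for the non-parallelepipeds in this class. The bound $6$ is known for several special families, parallelepipeds excepted: zonotopes~\cite{Ma}, belt bodies~\cite{BM}, centrally symmetric cap bodies~\cite{IS} and $1$-unconditional bodies~\cite{SV}.

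Our main result gives the exact answer in the centrally symmetric case.

\begin{theorem}\label{thm:sym}
If $K\subset\E^3$ is a centrally symmetric convex body which is not a parallelepiped, then $C(K,\intr(K))\le6$. Moreover, $K$ is illuminated by three pairs of opposite directions.
\end{theorem}

The octahedron shows that $6$ cannot be decreased. Our second result needs no symmetry and strengthens the inequality $H_3\le8$.

\begin{theorem}\label{thm:gen}
Every convex body $K\subset\E^3$ can be covered by seven smaller homothetic copies of $K$ and one translate of $\frac23K$.
\end{theorem}

The second part of the conjecture would allow one to replace $\frac23$ by any positive number, while the ratio which the argument of~\cite{AHZ} gives for the last copy can be arbitrarily close to $1$. We do not remove the last copy: for general bodies without a centre of symmetry, the second part of the conjecture remains open.

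Both proofs start from the approach of~\cite{AHZ}, in which two opposite directions illuminate everything except a closed curve, and the curve is cut into six short arcs, each requiring one direction. We recall this in \cref{sec:curve}. The new step is to find arcs which are not short but can still be illuminated cheaply. In \cref{sec:sym} such arcs are produced by the best uniform approximation of the curve by a plane (\cref{lem:alt,lem:long}). In \cref{sec:gen} we choose a position of $K$ in which a short arc that needs two directions must be almost straight (\cref{cor:bad}), and we gain length by cutting the curve in the middle of such an arc (\cref{prop:five}).

\section{Reduction to a closed curve}\label{sec:curve}

The results of this section are known, and the proofs are included for completeness. Throughout the paper $K\subset\E^3$ is a convex body with $0\in\intr(K)$. A vector $v\neq0$ \emph{illuminates} $x\in K$ if $x+tv\in\intr(K)$ for some $t>0$. By convexity, the same is then true for all smaller $t>0$. Interior points are illuminated by every direction.

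\begin{lemma}\label{lem:cover}
If each point of a compact set $F\subset K$ is illuminated by one of $v_1,\dots,v_m$, then $F$ can be covered by $m$ smaller homothetic copies of $K$.
\end{lemma}

\begin{proof}
The sets $K\cap\bigcup_i(\intr(K)-tv_i)$, $t>0$, are open in $K$, grow as $t$ decreases, and cover $F$. Hence one of them contains $F$. For this $t$, the open sets $\bigcup_i(\lambda\,\intr(K)-tv_i)$, $0<\lambda<1$, grow with $\lambda$ and cover $F$, so again one of them contains $F$.
\end{proof}

For a non-empty compact set $X\subset\E^3$, let $h_X(u)=\max_{x\in X}\ip{x}{u}$ and
\[
W(X)=2\int_{S^2}\bigl(h_X(u)+h_X(-u)\bigr)\,d\sigma(u),
\]
where $\sigma$ is the uniform probability measure on the unit sphere. Thus $W$ is twice the mean width. It is monotone, positively homogeneous and additive under Minkowski sums, and it is unchanged by isometries and by taking the convex hull. Since $\int|\ip{e}{u}|\,d\sigma(u)=|e|/2$, the value of $W$ on a segment is its length. The total variation of $\ip{\cdot}{u}$ along a closed curve is at least twice the width of the curve in the direction $u$, so
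\begin{equation}\label{eqn:closed}
W(X)\le \ell/2\quad\text{if $X$ lies on a closed curve of length $\ell$.}
\end{equation}
Traversing a curve twice, we see that $W(X)\le\ell$ if $X$ lies on any curve of length $\ell$.

Call a unit vector $\xi$ \emph{admissible} for $K$ if no segment in the boundary $\partial K$ is parallel to $\xi$. By the theorem of Ewald, Larman and Rogers~\cite{ELR}, $\sigma$-almost every $\xi$ is admissible. Given an admissible $\xi$, let $\Pi$ be the orthogonal projection onto $\xi^\perp$, and define the shadow boundary
\[
\Gamma=\Gamma(K,\xi)=\{x\in K:\ \Pi x\text{ lies on the relative boundary of }\Pi K\}.
\]
Admissibility gives
\begin{equation}\label{eqn:fibre}
x\in\Gamma,\quad y\in K,\quad \Pi y=\Pi x\quad\Longrightarrow\quad y=x.
\end{equation}
Therefore $\Pi$ maps the compact set $\Gamma$ homeomorphically onto the relative boundary of $\Pi K$, and $\Gamma$ is a simple closed curve. If $x\in K\setminus\Gamma$, then the line $x+\R\xi$ meets $\intr(K)$. Thus \emph{the directions $\pm\xi$ illuminate $K\setminus\Gamma$.}

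\begin{lemma}[\cite{AHZ}]\label{lem:shadow}
There is an admissible $\xi$ for which the length of $\Gamma(K,\xi)$ is at most $2W(K)$.
\end{lemma}

\begin{proof}
Let $Q$ be a three-dimensional polytope. For an edge $e$ of $Q$, let $|e|$ be its length and $\theta_e$ the angle between the outer normals of the two facets containing $e$. The classical formula for the mean width reads $W(Q)=\frac1{2\pi}\sum_e|e|\theta_e$, see~\cite[Section~4.2]{Sc}. If $\xi$ is not parallel to a facet, then $\Gamma(Q,\xi)$ is the union of the edges whose two normals are separated by $\xi^\perp$. For a given edge this happens with probability $\theta_e/\pi$. Hence the average length of $\Gamma(Q,\xi)$ is $2W(Q)$.

Take polytopes $Q_j\supset K$ converging to $K$, and let $L_j(\xi)$ be the length of $\Gamma(Q_j,\xi)$. By Fatou's lemma, $\int\liminf_jL_j\,d\sigma\le2W(K)$. So there is a $\xi$, admissible for $K$ and for all $Q_j$, with $\liminf_jL_j(\xi)\le2W(K)$. Parametrize $\Gamma(Q_j,\xi)$ and $\Gamma(K,\xi)$ as $\gamma_j(\varphi)$ and $\gamma(\varphi)$, where $\varphi$ is the polar angle of the projection. Every limit point of the sequence $\gamma_j(\varphi)$ belongs to $K$ and has the same projection as $\gamma(\varphi)$, so $\gamma_j(\varphi)\to\gamma(\varphi)$ by~\eqref{eqn:fibre}. Length is lower semicontinuous under pointwise convergence, and the lemma follows.
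\end{proof}

\section{Centrally symmetric bodies}\label{sec:sym}

In this section $K=-K$, and $K$ is not a parallelepiped. We normalize $K$ as in~\cite{AHZ}.

\begin{lemma}\label{lem:john}
After an invertible linear map, $K$ contains the ball of diameter $1$ centred at the origin, and $W(K)<3$.
\end{lemma}

\begin{proof}
Make this ball the ellipsoid of maximal volume in $K$. By John's theorem~\cite{Jo}, there are finitely many unit vectors $u_j$ with $h_K(\pm u_j)=\frac12$ and weights $c_j>0$ such that $x=\sum_jc_j\ip{x}{u_j}u_j$ for all $x$. In particular, $\sum_jc_j=3$. It follows that
\[
K\subset Z:=\sum_j\frac{c_j}2[-u_j,u_j],\qquad W(Z)=3.
\]
If $W(K)=3$, then $K=Z$, and for every $i$
\[
\sum_jc_j|\ip{u_i}{u_j}|=2h_K(u_i)=1=\sum_jc_j\ip{u_i}{u_j}^2.
\]
Then any two of the $u_j$ are parallel or orthogonal, so $K=Z$ is a parallelepiped, which was excluded.
\end{proof}

Put $K$ in this position and use \cref{lem:shadow} to fix an admissible $\xi$ for which $\Gamma$ has length less than $6$. Clearly, $\Gamma=-\Gamma$. We will illuminate $\Gamma$ by two pairs of opposite directions.

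Among all linear functionals $f$ with $f(\xi)=1$, choose one which minimizes
\[
\delta:=\max_{x\in\Gamma}|f(x)|=\max_{x\in\Gamma}f(x).
\]
The minimum exists, since these functionals have the form $\ip{\xi+y}{\cdot}$ with $y\in\xi^\perp$, and the maximum tends to infinity with $|y|$. The next lemma is a version of Chebyshev's alternation argument.

\begin{lemma}\label{lem:alt}
If $\delta>0$, then there are $a,b\in\Gamma$ with $f(a)=\delta$ and $f(b)=-\delta$ such that $\Pi a$, $\Pi b$ are linearly independent and the arc
\[
J=\{x\in\Gamma:\ \Pi x=\alpha\Pi a+\beta\Pi b\text{ for some }\alpha,\beta\ge0\}
\]
has length less than $1$.
\end{lemma}

\begin{proof}
Let $A=\{x\in\Gamma:f(x)=\delta\}$. We claim that $0\in\conv(\Pi A)$. Otherwise there is $y\in\xi^\perp$ with $\ip{y}{\cdot}>0$ on $A$, and hence on a neighbourhood of $A$. For small $t>0$, the functional $f-t\ip{y}{\cdot}$ is then less than $\delta$ everywhere on $\Gamma$, contrary to the choice of $f$.

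The origin does not lie on a segment $[\Pi x,\Pi x']$ with $x,x'\in A$. Indeed, the symmetry of $\Pi K$ would give $\Pi x'=-\Pi x$, so $x'=-x$ by~\eqref{eqn:fibre}, and $f(x')=-\delta\ne\delta$. By Carath\'eodory's theorem, the origin is therefore an interior point of a triangle with vertices $\Pi a_1,\Pi a_2,\Pi a_3$, where $a_i\in A$. The six points
\[
a_1,\ -a_3,\ a_2,\ -a_1,\ a_3,\ -a_2
\]
follow each other on $\Gamma$ in this cyclic order. Consecutive points have linearly independent projections, and the values of $f$ alternate between $\delta$ and $-\delta$. Take as $J$ the shortest of the six resulting arcs.
\end{proof}

The key observation is that a single pair of opposite directions illuminates the four arcs other than $\pm J$, whatever their lengths.

\begin{lemma}\label{lem:long}
In the setting of \cref{lem:alt}, let $v=b-a+2\delta\xi$. Then every point of $\Gamma\setminus(J\cup(-J))$ is illuminated by $v$ or by $-v$.
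\end{lemma}

\begin{proof}
The vectors $a,b,\xi$ form a basis. Define a linear functional $w$ by $w(a)=w(b)=1$ and $w(\xi)=0$. The linear map $\Phi=(w,f):\E^3\to\R^2$ is onto, and its kernel is $\R v$.

Let $x\in\Gamma\setminus(J\cup(-J))$. Then $\Pi x=\alpha\Pi a+\beta\Pi b$ with $\alpha\beta<0$, and $w(x)=\alpha+\beta$. We first show that $|w(x)|<1$. Suppose not. Replacing $x$ by $-x$ if necessary, we have $\alpha+\beta\ge1$. If $\alpha>0>\beta$, then the coefficients in
\[
y=\frac1\alpha\,x+\frac{-\beta}{\alpha}\,b
\]
are positive and their sum is at most $1$, so $y\in K$. Also $\Pi y=\Pi a$, so $y=a$ by~\eqref{eqn:fibre}, that is, $x=\alpha a+\beta b$. If $\beta>0>\alpha$, we get the same equality by interchanging the roles of $a$ and $b$. In both cases
\[
|f(x)|=|\alpha-\beta|\,\delta>(\alpha+\beta)\delta\ge\delta,
\]
which is impossible. Hence
\[
\Phi(x)\in(-1,1)\times[-\delta,\delta].
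\]

The convex set $\Phi(K)$ contains the rectangle $[-1,1]\times[-\delta,\delta]$, whose vertices are $\pm\Phi(a)$ and $\pm\Phi(b)$. Suppose that $\Phi(x)$ is a boundary point of $\Phi(K)$. Then it lies in the relative interior of a horizontal side of the rectangle, and the line through this side supports $\Phi(K)$. By symmetry, $K$ lies between the planes $f=\delta$ and $f=-\delta$. These planes pass through $a$ and $b$, and they are at distance at least $1$ because $K$ contains a ball of diameter $1$. But $|a-b|<1$ by \cref{lem:alt}, a contradiction.

So $\Phi(x)\in\intr(\Phi(K))=\Phi(\intr(K))$, which means that the line $x+\R v$ meets $\intr(K)$.
\end{proof}

\begin{proof}[Proof of \cref{thm:sym}]
Suppose that $\delta>0$, and let $p$ be the point dividing $J$ into two arcs of equal length. For $x\in J$ we have $|x-p|<\frac12$, so $x-p\in\intr(K)$. Thus $-p$ illuminates $J$, and $p$ illuminates $-J$. By \cref{lem:long}, the directions $\pm\xi,\pm v,\pm p$ illuminate $K$.

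If $\delta=0$, then $\Gamma$ is the relative boundary of the planar section $S=K\cap\ker f$, and the relative interior of $S$ lies in $\intr(K)$. The segments in $\Gamma$ have at most countably many directions, so we can choose a non-zero $v\in\ker f$ parallel to none of them. The two supporting lines of $S$ parallel to $v$ touch $S$ at two opposite points $\pm p$, and all other points of $\Gamma$ are illuminated by $v$ or $-v$. Again, $\pm\xi,\pm v,\pm p$ illuminate $K$.

In both cases \cref{lem:cover} completes the proof.
\end{proof}

\begin{remark}
Any two vertices of an octahedron lie on distinct parallel supporting planes, so no smaller homothetic copy contains both. Hence the bound $6$ is attained.
\end{remark}

\begin{remark}
The bound $6$ also holds for every body $K+M$, symmetric or not, where $K$ is as in \cref{thm:sym} and $M$ is compact and convex. Indeed, a direction which illuminates $x\in K$ illuminates $x+y\in K+M$ for all $y\in M$.
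\end{remark}

\section{Arbitrary bodies}\label{sec:gen}

Now $K$ is an arbitrary convex body, and we replace John's position by the position of minimal mean width (see~\cite{GM}). Since $W(AK)\to\infty$ as $\|A\|\to\infty$, the minimum of $W(AK)$ over linear maps with $\det A=1$ is attained. After a linear map we may thus assume that
\begin{equation}\label{eqn:position}
W(K)=3,\qquad W(AK)\ge3(\det A)^{1/3}\quad\text{whenever }\det A>0.
\end{equation}

Call a compact set $X\subset K$ \emph{good} if one direction illuminates all of its points, and \emph{bad} otherwise. A vector $v$ illuminates $x\in\partial K$ if and only if $\ip{n}{v}<0$ for every outer unit normal $n$ of $K$ at $x$. The outer unit normals at the points of $X\cap\partial K$ form a compact set. By the separation theorem, $X$ is bad exactly when the convex hull of this set contains the origin. By Carath\'eodory's theorem, this means that there are $k\le4$ points $x_i\in X\cap\partial K$, not necessarily distinct, and non-zero outer normals $n_i$ at $x_i$ with
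\begin{equation}\label{eqn:normals}
\sum_{i=1}^kn_i=0,\qquad\sum_{i=1}^k\ip{n_i}{x_i}=1.
\end{equation}
The second equality is only a normalization, since $\ip{n_i}{x_i}=h_K(n_i)>0$. A description of this kind is also used in~\cite{BB} in the study of shortest billiard trajectories.

The first half of the next proof is the standard variational argument of Lewis~\cite{Lew}.

\begin{lemma}\label{lem:trace}
If~\eqref{eqn:normals} holds, then for any points $z_1,\dots,z_k\in\E^3$
\[
\sum_{i=1}^k\ip{n_i}{z_i}\le W(\{z_1,\dots,z_k\}).
\]
\end{lemma}

\begin{proof}
For a linear map $M$ and $t>0$ we have $(I+tM)K\subset K+tMK$. By~\eqref{eqn:position}, for small $t$,
\[
3+tW(MK)\ge3\det(I+tM)^{1/3}=3+t\tr M+O(t^2),
\]
whence $\tr M\le W(MK)$.

Take $My=\sum_i\ip{n_i}{y}z_i$, so that $\tr M=\sum_i\ip{n_i}{z_i}$. For $y\in K$, the numbers $\ip{n_i}{x_i-y}$ are non-negative, and their sum is $1$ by~\eqref{eqn:normals}. The identity
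\[
My=\sum_i\ip{n_i}{x_i}z_i-\sum_i\ip{n_i}{x_i-y}z_i
\]
shows that $MK$ lies in a translate of $-\conv\{z_1,\dots,z_k\}$. Therefore $W(MK)\le W(\{z_1,\dots,z_k\})$.
\end{proof}

\begin{corollary}\label{cor:bad}
(i) If $X$ is bad, then $W(X)\ge1$. In particular, if a bad arc has length $\ell$ and its endpoints are at distance $d$, then $\ell+d\ge2$ and $\ell\ge1$.\\
(ii) A compact set $X\subset\E^3$ with $W(X)<\mu$ lies in the interior of a translate of $\mu K$.
\end{corollary}

\begin{proof}
(i) Take $z_i=x_i$ in \cref{lem:trace}. For an arc, join its endpoints by a segment and use~\eqref{eqn:closed} and $d\le\ell$.

(ii) We may assume that $X$ has at least two points. Let $\nu>0$ be the least number such that $X+y\subset\nu K$ for some $y$. Then $\nu^{-1}(X+y)\subset K$ lies in no smaller homothetic copy of $K$, so it is bad by \cref{lem:cover}. By~(i), $\nu\le W(X)<\mu$, and so $\nu K\subset\intr(\mu K)$.
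\end{proof}

By \cref{lem:shadow}, fix an admissible $\xi$ for which $\Gamma$ has length $L\le6$. Let $\gamma:\R\to\Gamma$ be an $L$-periodic parametrization by arc length, so that $|\gamma'|=1$ almost everywhere. We call an interval $[s,t]$ good or bad according to whether $\gamma([s,t])$ is good or bad.

\begin{proposition}\label{prop:five}
Some interval of length greater than $\frac{16}3$ is a union of five good intervals.
\end{proposition}

\begin{proof}
The interval $[0,L]$ is bad, since every unit vector in $\xi^\perp$ is an outer normal at some point of $\Gamma$. A limit of bad intervals is bad, because we can pass to the limit in a vanishing convex combination of four outer unit normals. Hence there is a shortest bad interval. After a shift of the parameter, it is $[0,\ell]$. Write $\ell=1+g$ and $d=|\gamma(\ell)-\gamma(0)|$. By \cref{cor:bad}~(i),
\begin{equation}\label{eqn:chord}
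g\ge0,\qquad d\ge1-g.
\end{equation}
All intervals shorter than $\ell$ are good. If $g>\frac1{15}$, then $5\ell>\frac{16}3$ and we are done. So assume that $g\le\frac1{15}$.

We move the second half of the arc $\gamma([0,\ell])$ away from $\gamma(0)$. (Moving boundary points away from a point of $K$ is also the idea behind~\cite[Lemma~4]{Pa}.) For $t\in[\frac\ell2,\ell]$ put
\[
\tau(t)=\frac{2t+\ell}{3\ell},\qquad B(t)=\frac{\gamma(t)-\gamma(0)}{\tau(t)},\qquad z(t)=\gamma(0)+B(t),
\]
and put $z(t)=\gamma(t)$ for $t>\ell$. The function $\tau$ increases from $\frac23$ to $1$, so the curve $z$ is continuous, and $z(t)-\gamma(t)$ is a non-negative multiple of $\gamma(t)-\gamma(0)$. Since $\gamma(0)\in K$, for every $t\ge\frac\ell2$ and every outer normal $n$ at $\gamma(t)$ we have
\begin{equation}\label{eqn:push}
\ip{n}{z(t)}\ge\ip{n}{\gamma(t)}.
\end{equation}

Let us estimate the length $P$ of $z$ on $[\frac\ell2,\ell]$. With $\kappa=\tau'=\frac2{3\ell}$, almost everywhere on this interval
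\[
B'=\frac{\gamma'-\kappa B}{\tau},\qquad
\bigl(\kappa\tau|B|^2\bigr)'=2\kappa\ip{B}{\gamma'}-\kappa^2|B|^2=1-|\gamma'-\kappa B|^2.
\]
We integrate the second identity and use $|\gamma(\frac\ell2)-\gamma(0)|\le\frac\ell2$:
\[
\int_{\ell/2}^{\ell}|\gamma'-\kappa B|^2\,dt
=\frac\ell2-\kappa d^2+\frac{3\kappa}2\bigl|\gamma(\tfrac\ell2)-\gamma(0)\bigr|^2
\le\frac{3\ell}4-\frac{2d^2}{3\ell}.
\]
Also $\int_{\ell/2}^\ell\tau^{-2}\,dt=\frac{3\ell}4$. The Cauchy--Schwarz inequality and~\eqref{eqn:chord} now give
\[
P^2\le\frac{9\ell^2}{16}-\frac{d^2}2\le\frac{1+34g+g^2}{16}.
\]
The quadratic polynomial
\[
16\bigl(\tfrac13+2g\bigr)^2-(1+34g+g^2)=63g^2-\tfrac{38}3g+\tfrac79
\]
has discriminant $(\frac{38}3)^2-14^2<0$, so it is positive. Therefore $P<\frac13+2g$, and we can choose $r$ with
\[
0<\tfrac23-2g<r<1-P.
\]

We claim that $[\frac\ell2,\ell+r]$ is good. Otherwise~\eqref{eqn:normals} holds for some points $x_i=\gamma(t_i)$ with $t_i$ in this interval. The points $z_i=z(t_i)$ lie on a curve of length $P+r$, so by~\eqref{eqn:push} and \cref{lem:trace}
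\[
1=\sum_i\ip{n_i}{x_i}\le\sum_i\ip{n_i}{z_i}\le W(\{z_1,\dots,z_k\})\le P+r<1,
\]
a contradiction. The same argument applied to $t\mapsto\gamma(\ell-t)$ shows that $[-r',\frac\ell2]$ is good for some $r'>\frac23-2g$.

Finally, append to $[-r',\ell+r]$ three consecutive intervals, each slightly shorter than $\ell$ and hence good. The total length can be made arbitrarily close to
\[
4\ell+r+r'>4(1+g)+2\bigl(\tfrac23-2g\bigr)=\tfrac{16}3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \cref{thm:gen}]
Take $\pm\xi$ and one direction for each of the five intervals from \cref{prop:five}. The points of $K$ which are not illuminated by these seven directions, if there are any, lie on a closed subarc of $\Gamma$ of length less than $6-\frac{16}3=\frac23$. By \cref{cor:bad}~(ii), they all belong to the interior of one translate $K'$ of $\frac23K$. The compact set $K\setminus\intr(K')$ is illuminated by the seven directions, so by \cref{lem:cover} it can be covered by seven smaller homothetic copies of $K$.
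\end{proof}

\begin{thebibliography}{99}

\bibitem{AHZ} D.~Aiger, S.~Har-Peled and G.~\v{Z}u\v{z}i\'c, \emph{Hadwiger's covering conjecture in three dimensions}, arXiv:2611.32334 (2026).

\bibitem{BB} D.~Bezdek and K.~Bezdek, \emph{Shortest billiard trajectories}, Geom. Dedicata \textbf{141} (2009), 197--206.

\bibitem{BK} K.~Bezdek and M.~A.~Khan, \emph{The geometry of homothetic covering and illumination}, in: Discrete Geometry and Symmetry, Springer, 2018, 1--30.

\bibitem{Bo} V.~Boltyanski, \emph{The problem of illuminating the boundary of a convex body}, Izv. Mold. Fil. AN SSSR \textbf{76} (1960), 77--84.

\bibitem{BM} V.~Boltyanski and H.~Martini, \emph{Covering belt bodies by smaller homothetical copies}, Beitr\"age Algebra Geom. \textbf{42} (2001), 313--324.

\bibitem{ELR} G.~Ewald, D.~G.~Larman and C.~A.~Rogers, \emph{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika \textbf{17} (1970), 1--20.

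\bibitem{GM} A.~A.~Giannopoulos and V.~D.~Milman, \emph{Extremal problems and isotropic positions of convex bodies}, Israel J. Math. \textbf{117} (2000), 29--60.

\bibitem{Go} Y.~Gorodzha, \emph{Fractional illumination and the optimal exponential rate in Hadwiger's covering conjecture}, arXiv:2609.23913 (2026).

\bibitem{Ha} H.~Hadwiger, \emph{Ungel\"oste Probleme Nr.~20}, Elem. Math. \textbf{12} (1957), 121.

\bibitem{IS} I.~Ivanov and C.~Strachan, \emph{On the illumination of centrally symmetric cap bodies in small dimensions}, J. Geom. \textbf{112} (2021).

\bibitem{Jo} F.~John, \emph{Extremum problems with inequalities as subsidiary conditions}, in: Studies and Essays Presented to R.~Courant, Interscience, 1948, 187--204.

\bibitem{La84} M.~Lassak, \emph{Solution of Hadwiger's covering problem for centrally symmetric convex bodies in $E^3$}, J. London Math. Soc. (2) \textbf{30} (1984), 501--511.

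\bibitem{La88} M.~Lassak, \emph{Covering the boundary of a convex set by tiles}, Proc. Amer. Math. Soc. \textbf{104} (1988), 269--272.

\bibitem{La98} M.~Lassak, \emph{Covering a three-dimensional convex body by smaller homothetic copies}, Beitr\"age Algebra Geom. \textbf{39} (1998), 259--262.

\bibitem{Le} F.~W.~Levi, \emph{\"Uberdeckung eines Eibereiches durch Parallelverschiebungen seines offenen Kerns}, Arch. Math. \textbf{6} (1955), 369--370.

\bibitem{Lew} D.~R.~Lewis, \emph{Ellipsoids defined by Banach ideal norms}, Mathematika \textbf{26} (1979), 18--29.

\bibitem{LT} G.~Livshyts and K.~Tikhomirov, \emph{Cube is a strict local maximizer for the illumination number}, Discrete Comput. Geom. \textbf{63} (2020), 209--228.

\bibitem{Ma} H.~Martini, \emph{Some results and problems around zonotopes}, in: Intuitive Geometry (Si\'ofok, 1985), North-Holland, 1987, 383--418.

\bibitem{Pa} I.~Papadoperakis, \emph{An estimate for the problem of illumination of the boundary of a convex body in $E^3$}, Geom. Dedicata \textbf{75} (1999), 275--285.

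\bibitem{Pr} A.~Prymak, \emph{A new bound for Hadwiger's covering problem in $\mathbb{E}^3$}, SIAM J. Discrete Math. \textbf{37} (2023), 17--24.

\bibitem{Sc} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{SV} W.~R.~Sun and B.-H.~Vritsiou, \emph{Illuminating $1$-unconditional convex bodies in $\mathbb{R}^3$ and $\mathbb{R}^4$, and certain cases in higher dimensions}, arXiv:2407.11331 (2024).

\bibitem{Wu} S.~Wu, \emph{Five antipodal points and the illumination of a three-dimensional convex body}, arXiv:2612.08811 (2026).

\end{thebibliography}

\end{document}
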